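\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{notation}[subsection]{Notation}
\theoremstyle{remark}
\newtheorem{remarks}[subsection]{Remarks}

\def\la{\langle}
\def\ra{\rangle}
\def\cA{\mathcal{A}}
\def\cD{\mathcal{D}}
\def\cK{\mathcal{K}}
\def\cN{\mathcal{N}}
\def\cR{\mathcal{R}}
\def\HH{\mathcal{H}}
\def\CC{\mathbb{C}}
\def\NN{\mathbb{N}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\eps{\varepsilon}

\begin{document}
\sloppy

\title{On locally Fock quantum fields in four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in four space-time dimensions Haag's theorem remains true
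if the equivalence with a free field at a fixed time is only required
on a bounded region: a relativistic theory of finitely many canonical
scalar fields which has finite propagation speed and is locally Fock
must be free. We assume no field equation, no energy bounds, and no
moments of the fields beyond the second.
\end{abstract}

\maketitle

\section{Introduction}

The interaction picture of quantum field theory starts from the
time-zero fields of a free theory and tries to equip them with a new
time evolution. Haag's theorem \cite{Ha,SW} says that this fails for
relativistic fields: a field which is unitarily equivalent to a free
field at one instant is itself free. Its proof, like that of Weiner's
algebraic version \cite{We}, relies on the equivalence over a region
of infinite volume. In two space-time dimensions this is the only
obstacle. Glimm and Jaffe \cite{GJ3} showed that the interacting
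$\phi^4_2$ field is \emph{locally Fock}, which means that on each
bounded region its time-zero fields are equivalent to those of the free
field.

It is natural to ask whether an interacting field in the physical
dimension four can be locally Fock. Perturbation theory suggests that
it cannot, and so does the $\phi^4_3$ model, where one has to leave
Fock space even in the presence of a space cutoff \cite{Gl,Ec}. To our
knowledge, however, the question has remained open. The closest general
results are the theorems of Powers \cite{Po} for Fermi fields and of
Baumann \cite{Ba} for Bose fields, which deduce the absence of
interaction from irreducible canonical relations. They assume, among
other regularity conditions, that the time derivatives of all canonical
variables exist as operators at a sharp time. Even so, Baumann's
theorem yields a free field only in more than three space dimensions.
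The triviality theorem of Aizenman and Duminil-Copin \cite{ADC} does
hold in four dimensions, but it concerns the limits of particular
ferromagnetic lattice models.

Here we will answer the question for any finite number of scalar
fields. If a theory of canonical scalar fields in $3+1$ dimensions has
finite propagation speed, and if it is locally Fock on a single ball,
then it is free (Theorem \ref{thm:main}). Corollary
\ref{cor:irreducible} gives a version in which, as in Haag's theorem,
the time-zero fields are assumed to be irreducible.

The difficulty is that the local Fock property is a qualitative
statement about bounded operators, whereas freeness has to be read off
from second moments, and these might be dominated by events of very
small probability. In Section \ref{sec:energy} we exclude this by an
estimate which holds uniformly on all length scales. With its help we
show in Section \ref{sec:moments} that the mass renormalization is
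finite, and in Section \ref{sec:haag} that the field equation is linear.

\section{Basic Definitions}

Our arguments need only the Weyl operators at time zero, the
translations, and the two-point function. We therefore formulate the
setting in terms of these data.

\begin{notation}
We fix the number $N\geq1$ of components. By $\cD$ we denote the space
of pairs $h=(f,g)$ with $f,g\in C_c^\infty(\RR^3,\RR^N)$, equipped with
the symplectic form $\sigma(h,h')=\int(f\cdot g'-g\cdot f')$. The open
ball of radius $R$ around $0\in\RR^3$ is $B_R$, and
$\hat f(k)=\int f(x)e^{-ik\cdot x}dx$.

Let $\rho$ be a Radon measure on $[0,\infty)$ with values in the real
symmetric positive semidefinite $N\times N$ matrices. Then $L^2(\rho)$
is the Hilbert space of $\CC^N$-valued functions $\psi(m,k)$ with
$$\|\psi\|^2=\int\psi(m,k)^*\,d\rho(m)\,\psi(m,k)\,
\frac{d^3k}{2(2\pi)^3p_0},\qquad p_0:=\sqrt{|k|^2+m^2}.$$
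For $h=(f,g)\in\cD$ we put $\hat h:=\hat f+ip_0\hat g$. The letters $c$
and $C$ stand for positive constants which may change from line to line.
\end{notation}

\begin{definition}\label{def:theory}
A \emph{canonical field theory} consists of
\begin{enumerate}
\item[(i)] a continuous unitary representation
$U(t,x)=e^{i(tH-x\cdot P)}$ of $\RR^4$ on a Hilbert space $\HH$, with
$H\geq|P|$, and an invariant unit vector $\Omega$;
\item[(ii)] a regular representation $W(h)=e^{i\Phi(h)}$ on $\HH$ of the
Weyl relations $W(h)W(h')=e^{-i\sigma(h,h')/2}W(h+h')$, $h,h'\in\cD$.
\end{enumerate}
We write $\omega=\la\Omega,\cdot\,\Omega\ra$,
$\alpha_z=\operatorname{Ad}U(z)$ and $\alpha_t=\alpha_{(t,0)}$, and we
let $\cA_R$ be the von Neumann algebra generated by the $W(h)$ with
support in $B_R$. We require:
\begin{enumerate}
\item[(a)] \emph{vacuum}: $\Omega$ is cyclic for the Weyl operators, and
$U(0,x)$ converges weakly to the projection onto $\CC\Omega$ as
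$|x|\to\infty$;
\item[(b)] \emph{covariance}: $\alpha_{(0,x)}(W(h))=W(h(\cdot-x))$;
\item[(c)] \emph{finite propagation speed}:
$\alpha_t(\cA_R)\subset\cA_{R+|t|}$;
\item[(d)] \emph{relativistic two-point function}: $\Omega$ is in the
domain of each $\Phi(h)$, and there are $v\in\RR^N$, a measure $\rho$
and an isometric embedding $L^2(\rho)\subset\Omega^\perp$ such that
$U(t,x)$ acts on $L^2(\rho)$ as multiplication by
$e^{i(tp_0-x\cdot k)}$ and
$$\Phi(h)\Omega=\Bigl(v\cdot\int f\Bigr)\Omega+\hat h .$$
\end{enumerate}
By $\Pi_E$ we denote the spectral projection of $H$ for $[0,E]$.
\end{definition}

\begin{remarks}
1) Consider hermitian scalar Wightman fields
$\phi=(\phi_1,\dots,\phi_N)$ with a unique vacuum, and let
$\Phi(f,g)=\phi(0,f)+\dot\phi(0,g)$ be their restrictions to time zero.
Then (d) is the K\"all\'en--Lehmann representation, and the convergence
in (a) is the cluster property. Condition (c) says that the fields at a
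later time are determined by the initial data in their causal past.

2) Since $\hat h\in L^2(\rho)$ for all $h$, and since the Weyl relations
give $2\operatorname{Im}\la\hat h,\hat h'\ra=\sigma(h,h')$, we have
\begin{equation}\label{eq:sumrule}
\int(1+m)\,d\operatorname{tr}\rho(m)<\infty,\qquad \rho([0,\infty))=1 .
\end{equation}

3) Passing to $\Phi(f,g)-v\cdot\int f$, we can and will assume $v=0$.
Let $\cK$ be the closure of $\{A\Omega\mid A=A^*\in\cA_1\}$. If
$F\in C_c^\infty(\RR^4,\RR^N)$ is supported in $|t|+|x|<1$, then
$\alpha_t(\Phi(F(t,\cdot),0))$ is self-adjoint and, by (c), affiliated
with $\cA_1$. It thus maps $\Omega$ into $\cK$. Integration over $t$
gives
\begin{equation}\label{eq:inK}
\hat F\in\cK,\qquad\text{where}\quad
\hat F(m,k):=\int F(t,x)e^{i(tp_0-x\cdot k)}\,dt\,dx .
\end{equation}
Replacing $F$ by $(\partial_t^2-\Delta)F$ multiplies $\hat F$ by $-m^2$.
\end{remarks}

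The \emph{free theory} with masses $m_1,\dots,m_N\geq0$ has
$\rho=\operatorname{diag}(\delta_{m_1},\dots,\delta_{m_N})$. It lives on
the symmetric Fock space over $L^2(\rho)$, where $U$ is given by second
quantization and $\Phi(h)$ is the sum of the creation and annihilation
operators of $\hat h$. The objects of the massless free theory will be
denoted by $W_0$, $\Phi_0$, $U_0$, $\Omega_0$, $\Pi_E^0$ and $\cA_R^0$.

\begin{definition}
A canonical field theory is \emph{locally Fock on $B_R$} if
$W_0(h)\mapsto W(h)$ extends to an isomorphism of von Neumann algebras
$\cA_R^0\to\cA_R$. We call it \emph{locally Fock} if this holds for some
$R>0$.
\end{definition}

\begin{remarks}
1) By a theorem of Eckmann and Fr\"ohlich \cite{EF} (see also
\cite[Proposition 2.1]{BV}), the free vacua of all masses $m\geq0$ in
three space dimensions are normal with respect to each other on the Weyl
algebra of any bounded region. So it does not matter which free theory
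we compare with. The subtraction of $v$ does not matter either, because
on a ball it is implemented by a Weyl operator.

2) For $r>0$ we define the \emph{theory at scale $r$} by
$$U^r(z)=U(rz),\qquad
W^r(f,g)=W\bigl(r^{-2}f(\cdot/r),r^{-1}g(\cdot/r)\bigr),$$
compare \cite{BV}. It is again a canonical field theory. Its algebras are
$\cA_R^r=\cA_{rR}$, and its measure $\rho^r$ is the image of $\rho$ under
$m\mapsto rm$. The massless free vacuum is invariant under this
rescaling.

3) By the choice of a unit of length we will always assume that a
locally Fock theory is locally Fock on $B_1$. The massless vacuum then
defines a normal state $\omega_0$ on $\cA_1$, which is faithful by the
Reeh--Schlieder theorem. Hence, for projections $Q_n\in\cA_1$,
\begin{equation}\label{eq:ac}
\omega_0(Q_n)\to0\quad\Longrightarrow\quad\omega(Q_n)\to0 .
\end{equation}
The theory at scale $r$ is locally Fock on $B_{1/r}$, with the same
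state $\omega_0$. The isomorphism with the free algebra respects spatial
translations which stay inside the ball, as it does so on Weyl operators.
\end{remarks}

\section{Local observables in states of bounded energy}\label{sec:energy}

We want to show that a local event which is improbable in the vacuum is
improbable in all states of bounded energy. The local Fock property is
not needed for this. All constants in this section are independent of
the theory, so that the results can be applied at every scale.

The first step is a version for bounded operators of the bounds on
$\dot\phi$ and $\nabla\phi$ of Glimm and Jaffe \cite{GJ4}; related
estimates for general local operators are due to Buchholz \cite{Bu2}.

\begin{lemma}\label{lem:escape}
For all $R,E>0$ there is $R'>0$ with the following property. If
$X\in\cA_R$, $0\leq X\leq1$, and $\Psi=\Pi_E\Psi$ is a unit vector, then
$$\la\Psi,\alpha_z(X)\Psi\ra\leq\omega(X)+\tfrac14$$
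for some $z\in\RR^4$ of Euclidean length $|z|\leq R'$.
\end{lemma}

\begin{proof}
Fix a smooth probability density $\theta$ supported in $|z|<1$, and put
$$\tilde X=\int\theta(z)\alpha_z(X)\,dz,\qquad
u(z)=\la\Psi,\alpha_z(\tilde X)\Psi\ra-\omega(X).$$
The operator $\tilde X$ and its first derivatives with respect to
translations lie in $\cA_{R+2}$ and have norm at most $C$.

Let $K$ be one of the positive self-adjoint operators $H\mp P_j$. For a
real $\varphi\in C_c(\RR^3)$ with $\|\varphi\|_2\leq1$ put
$Y=\int\varphi(x)\alpha_{(0,x)}(\tilde X)\,dx$ and $Y'=i[K,Y]$, which is
bounded. The algebras of disjoint balls commute, and so
$$\|[Y,Y']\|\leq C\iint_{|x-y|\leq2R+4}|\varphi(x)\varphi(y)|\,dx\,dy
\leq C_R .$$
The unitaries $e^{isY}$ preserve the domain of $K$, and on this domain
$$0\leq e^{iY}Ke^{-iY}=K-\int_0^1e^{isY}Y'e^{-isY}\,ds .$$
Consequently
$$\int\varphi(x)\,(\partial_t\pm\partial_j)u(0,x)\,dx
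=\la\Psi,Y'\Psi\ra\leq2E+C_R .$$
As $\varphi$, $j$ and the sign are arbitrary, $\|\nabla u(0,\cdot)\|_2$
is bounded in terms of $R$ and $E$.

Next, $u(0,x)\to0$ for $|x|\to\infty$. Indeed, if $A$ is a linear
combination of Weyl operators and $x$ is large, then
$\la A\Omega,\alpha_{(0,x)}(\tilde X)A\Omega\ra=
\la A^*A\Omega,U(0,x)\tilde X\Omega\ra$. By (a) this tends to
$\|A\Omega\|^2\omega(X)$, and the vectors $A\Omega$ are dense.

The Sobolev inequality in $\RR^3$ now bounds $\|u(0,\cdot)\|_6$ in terms
of $R$ and $E$. Thus $u(0,x)\leq\frac14$ at some point of a ball whose
radius depends only on $R$ and $E$. Since $\tilde X$ is an average of
translates of $X$, the assertion follows.
\end{proof}

We combine this with a quantitative form of the analyticity argument of
Reeh and Schlieder.

\begin{theorem}\label{thm:rare}
For all $E>0$ and $l\in\NN$ there is a constant $C_{E,l}$ such that for
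$0<\delta\leq\frac1{16}$ and every projection $q\in\cA_1$ with
$\omega(q)\leq\delta$ we have
$$\|\Pi_E\,q\|\leq C_{E,l}\,|\log\delta|^{-l}.$$
\end{theorem}

\begin{proof}
Fix a basis $z_1,\dots,z_4$ of $\RR^4$ of future timelike vectors and
put $V(w)=U(\sum_jw_jz_j)$. By the spectrum condition, $V$ extends to a
strongly continuous family of contractions on the set
$\operatorname{Im}w_j\geq0$, holomorphic in each $w_j$ in the open upper
half-plane. Put
$$Q=\int_{[0,1]^4}V(w)qV(w)^*\,dw,\qquad Y=(1+\delta^{-1/2}Q)^{-1}.$$
Then $0\leq Y\leq1$, and $Y\in\cA_R$ for a fixed $R$. Moreover
$$\omega(1-Y)\leq\delta^{-1/2}\omega(Q)\leq\tfrac14,\qquad
\|YQY\|\leq\delta^{1/2}.$$

Let $\eta=q\eta$ and $\Psi$ be unit vectors, and consider
$G(w)=\la\Psi,YV(w)\eta\ra$. We have $|G|\leq1$. For real $w$ we also
have $|G(w)|\leq\|V(w)qV(w)^*Y\Psi\|$, whence
$$\int_{[0,1]^4}|G|^2\leq\la\Psi,YQY\Psi\ra\leq\delta^{1/2}.$$
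By Jensen's inequality $\int_{[0,1]^4}\log|G|\leq\frac14\log\delta$.
Write $\mathbf i=(i,i,i,i)$ and let $w$ be real. The Poisson--Jensen
inequality, applied in each variable, bounds $\log|G(w+\mathbf i)|$ by
the integral of $\log|G|\leq0$ against a product of four Poisson
kernels. On the unit cube this product is at least $c(1+|w|)^{-8}$.
Since $\Psi$ was arbitrary, we get
$$\|YV(w+\mathbf i)\eta\|\leq\exp\bigl(-c(1+|w|)^{-8}|\log\delta|\bigr)
\leq C_l(1+|w|)^{8l}|\log\delta|^{-l}.$$

Choose $\vartheta\in C_c^\infty(\RR^4)$ which equals $1$ on
$\{|k|\leq p_0\leq E\}$ and vanishes for $p_0\geq E+1$, and put
$\zeta=\vartheta(H,P)\eta$. By Fourier inversion
$\vartheta(H,P)=\int\beta(w)V(w+\mathbf i)\,dw$ with a Schwartz function
$\beta$. Therefore
\begin{equation}\label{eq:small}
\|YU(z)\zeta\|\leq C_{E,l}(1+|z|)^{8l}|\log\delta|^{-l}
\qquad(z\in\RR^4).
\end{equation}
If $\zeta\neq0$, we apply Lemma \ref{lem:escape} to $1-Y$ and
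$\zeta/\|\zeta\|$. It provides a point $z$, bounded in terms of $E$, with
$\la U(z)\zeta,YU(z)\zeta\ra\geq\frac12\|\zeta\|^2$. Hence
$\|\Pi_E\eta\|\leq\|\zeta\|\leq2\|YU(z)\zeta\|$, and \eqref{eq:small}
gives the result.
\end{proof}

In particular, local vectors of bounded energy can be created, up to a
small error, by operators of controlled norm.

\begin{corollary}\label{cor:bounded}
For all $C_0,\eta>0$ there is $\lambda\geq1$ with the following property.
If $\xi\in\cK$ satisfies $\|\xi\|\leq C_0$ and $\|H\xi\|\leq C_0$, then
there is a self-adjoint $S\in\cA_1$ with $\|S\|\leq\lambda$ and
$\|S\Omega-\xi\|\leq\eta$.
\end{corollary}

\begin{proof}
Take $A=A^*\in\cA_1$ with $\|A\Omega-\xi\|\leq\eta/3$, and put
$q=1(|A|>\lambda)$ and $S=(1-q)A$. Then
$\omega(q)\leq(C_0+\eta)^2/\lambda^2$ and
$$\|S\Omega-\xi\|\leq\eta/3+\|q\xi\|\leq\eta/3+C_0/E+C_0\|q\Pi_E\|.$$
Choose $E=3C_0/\eta$, and then $\lambda$ according to Theorem
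\ref{thm:rare}.
\end{proof}

We will also use that correlations at large spacelike distance come from
low energies only. This is the familiar mechanism behind the cluster
theorem \cite{AHR,Fr}.

\begin{lemma}\label{lem:cluster}
Let $\mu_+$ and $\mu_-$ be finite complex measures on $[0,\infty)$ and
$(-\infty,0]$, respectively, whose Fourier transforms agree on $[-D,D]$.
Then, for all $E>0$ and $l\in\NN$,
$$|\mu_+(\RR)|\leq|\mu_+|([0,E])+C_l(ED)^{-l}(\|\mu_+\|+\|\mu_-\|).$$
\end{lemma}

\begin{proof}
By scaling we may take $E=1$. Let $0\leq\tau\leq1$ be smooth, equal to
$0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. The functions
$\tau_n=\tau-\tau(\cdot-n)$ have compact support, and each of their
derivatives of order at least one is bounded in $L^1$ uniformly in $n$.
So their Fourier transforms are bounded by $C_l|t|^{-l-1}$, and
$$\Bigl|\int\tau_n\,d\mu_+\Bigr|=\Bigl|\int\tau_n\,d(\mu_+-\mu_-)\Bigr|
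\leq C_lD^{-l}(\|\mu_+\|+\|\mu_-\|).$$
Let $n\to\infty$ and note that $|\int(1-\tau)\,d\mu_+|\leq|\mu_+|([0,1])$.
\end{proof}

\section{Moments of the K\"all\'en--Lehmann measure}\label{sec:moments}

The weight of $\rho$ at masses of order $1/r$ measures how far the free
annihilation operators of wave length $r$ are from annihilating
$\Omega$. The unit ball has room for about $r^{-3}$ such operators. If
the weight is too large, then we can combine them into an observable
which distinguishes $\omega$ from $\omega_0$ better than \eqref{eq:ac}
permits.

\begin{notation}
From now on $F\in C_c^\infty(\RR^4)$ is a fixed even probability density
supported in $|t|+|x|<\frac14$. Note that $\hat F$ is real and that
$\hat F\geq\frac12$ for $p_0\leq4$. By $e_1$ we denote the first basis
vector of $\RR^N$.
\end{notation}

\begin{theorem}\label{thm:moments}
In a locally Fock canonical field theory we have
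$$\int_{[0,\Lambda]}m^4\,d\operatorname{tr}\rho(m)=O(\Lambda^{5/4})
\qquad(\Lambda\to\infty).$$
In particular, the matrix $M:=\int m^2\,d\rho(m)$ exists.
\end{theorem}

\begin{proof}
The second assertion follows from the first by a dyadic decomposition.
For the first it suffices to treat each diagonal entry of $\rho$. Assume
that the bound fails for, say, $\rho_{11}$.

\emph{Step 1: choice of the scales.} Put
$$\gamma_n=8^{-n}\int_{[0,2^n]}m^4\,d\rho_{11},\qquad
s_n=\sum_{j\geq n}\gamma_j .$$
The series converges by \eqref{eq:sumrule}. We claim that infinitely
many $n$ satisfy
\begin{equation}\label{eq:scales}
\gamma_n\geq\frac{2^{-7n/4}}{2n^2},\qquad s_n\leq n^2\gamma_n,\qquad
\gamma_{n+j}\leq2^j\gamma_n\quad(j\geq0).
\end{equation}
By assumption there are arbitrarily large $n_0\geq2$ with
$\gamma_{n_0}\geq2^{-7n_0/4}$. Whenever $s_j>j^2\gamma_j$ we have
$s_{j+1}>(1-j^{-2})s_j$. Since $\prod_{j\geq2}(1-j^{-2})=\frac12$ and
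$s_j\to0$, there is a first $n_1\geq n_0$ with
$s_{n_1}\leq n_1^2\gamma_{n_1}$, and it satisfies
$s_{n_1}\geq\gamma_{n_0}/2$. Let $n$ maximize $2^{-j}\gamma_j$ over
$j\geq n_1$. Then $\gamma_n\geq\gamma_{n_1}$ and $s_n\leq s_{n_1}$, and
\eqref{eq:scales} follows.

Take such an $n$, sufficiently large, and put
$$r=2^{-n},\qquad \eps=(r\gamma_n)^{1/2},\qquad L=r^{-1/30}.$$
For the rest of the proof we work in the theory at scale $r$ and omit
the superscript $r$. Constants do not depend on $n$, and $O(r^\infty)$
means $O(r^l)$ for every $l$. For the rescaled measure we have
$\int_{[0,2^j]}m^4\,d\rho_{11}=r8^j\gamma_{n+j}$. Thus
\eqref{eq:scales} gives
\begin{gather}
\int_{[0,1]}m^4\,d\rho_{11}=\eps^2\geq\frac{r^{11/4}}{2n^2},\qquad
\int_{[0,t]}m^4\,d\rho_{11}\leq16t^4\eps^2\quad(t\geq1),
\label{eq:eps}\\
\int\min(m^4,m)\,d\rho_{11}\leq8rs_n\leq8n^2\eps^2 .\label{eq:tail}
\end{gather}

\emph{Step 2: a local annihilation operator.} Let $u$ be the real
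function with
$$\hat u(k)=\exp\Bigl(-\frac1{|k|^2-1}-\frac1{4-|k|^2}\Bigr)
\qquad(1<|k|<2)$$
and $\hat u=0$ elsewhere. Both $\hat u$ and $|k|\hat u$ belong to the
Gevrey class of order $2$. Hence $u$, $|\nabla|u$ and all their
derivatives are $O(e^{-c|x|^{1/2}})$. Fix $\theta\in C_c^\infty(B_1)$,
real and equal to $1$ on $B_{1/2}$, and put
$$f=\theta(\cdot/n^3)\,(|\nabla|u)\,e_1,\qquad
g=\theta(\cdot/n^3)\,u\,e_1 .$$
The cutoff causes an error $O(r^\infty)$ in each Schwartz seminorm. Put
$$X_1=\Phi(f,0),\qquad X_2=\Phi(0,g),\qquad a=X_1+iX_2 .$$
By (d) and \eqref{eq:sumrule},
\begin{equation}\label{eq:a}
a\Omega=\hat f-p_0\hat g=-\frac{m^2\,\hat u}{p_0+|k|}\,e_1+O(r^\infty).
\end{equation}
From \eqref{eq:eps} and \eqref{eq:tail} we obtain
\begin{equation}\label{eq:anorm}
\|\Pi_5\,a\Omega\|\leq C\eps,\qquad\|a\Omega\|\leq Cn\eps .
\end{equation}

We replace $a$ by the bounded operator
$$b=(1-q_1)X_1+i(1-q_2)X_2,\qquad q_j=1(|X_j|>L).$$
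It lies in $\cA_L$ and has norm at most $2L$. In the massless free
theory the vector \eqref{eq:a} is $O(r^\infty)$, and $X_1,X_2$ are
centred Gaussians of bounded variance. Thus
\begin{equation}\label{eq:bfree}
\omega_0(b^*b)=O(r^\infty).
\end{equation}
We claim that
\begin{equation}\label{eq:ab}
\|\Pi_5(a-b)\Omega\|\leq\sum_{j=1}^2\|\Pi_5q_j\|\,\|q_jX_j\Omega\|
\leq C\eps/n .
\end{equation}

To estimate the second factors, note that $X_1,X_2$ form a Weyl pair
with commutator $i\beta$, where $\beta=\int f\cdot g$ has a positive
limit as $n\to\infty$. By the Stone--von Neumann theorem this pair is a
multiple of the Schr\"odinger pair. Let $p$ be the projection onto the
kernel of $a$. In unit vectors from the range of $p$, each $X_j$ is a
centred Gaussian of variance $\beta/2$. On the orthogonal complement
$a^*a\geq2\beta$, so that $X_1^2+X_2^2=a^*a+\beta\leq2a^*a$ there, in the
sense of forms. Writing $\Omega=p\Omega+(1-p)\Omega$, we find
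$$\|q_jX_j\Omega\|\leq O(r^\infty)+2\|a\Omega\|\leq Cn\eps .$$

For the first factors, use a partition of unity to write
$f=f_1+\dots+f_J$ with $J\leq Cn^9$, where each $f_y$ is supported in a
ball of radius $1$ and $\|\Phi(f_y,0)\Omega\|\leq C$. The operators
$\Phi(f_y,0)$ commute strongly, and so
$$q_1\leq\sum_{y=1}^J1\bigl(|\Phi(f_y,0)|>L/J\bigr).$$
Each projection on the right has vacuum expectation at most
$CJ^2/L^2\leq e^{-cn}$. Theorem \ref{thm:rare} with $l=7$, together with
translation invariance, yields
$\|\Pi_5q_1\|^2\leq CJn^{-14}\leq Cn^{-4}$. The same argument applies to
$q_2$, and \eqref{eq:ab} is proved.

\emph{Step 3: an observable with expectation of order $\eps$.} Consider
$$\xi=-\eps^{-1}m^2\hat F\,e_1 .$$
By \eqref{eq:inK} we have $\xi\in\cK$. Since $\hat F$ decreases rapidly,
\eqref{eq:eps} gives $\|\xi\|\leq C$ and $\|H\xi\|\leq C$. Fix an even
function $\kappa\in C_c^\infty((-4,4))$ with $0\leq\kappa\leq1$ and
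$\kappa=1$ on $[-3,3]$. By \eqref{eq:a},
$$\la\xi,\kappa(H)a\Omega\ra=\eps^{-1}\int m^4\,d\rho_{11}
\int\frac{\hat F\,\kappa(p_0)\,\hat u}{p_0+|k|}\,
\frac{d^3k}{2(2\pi)^3p_0}+O(r^\infty).$$
The inner integral is non-negative, and it is at least $c$ for $m\leq1$.
Together with \eqref{eq:eps}, \eqref{eq:anorm} and \eqref{eq:ab} this
gives
$$|\la\xi,\kappa(H)b\Omega\ra|\geq c\eps,\qquad
\|\Pi_5b\Omega\|\leq C\eps .$$
Corollary \ref{cor:bounded}, with a small $\eta$ independent of $n$,
now provides a self-adjoint $S_0\in\cA_1$ with $\|S_0\|\leq C$ and
$|\la S_0\Omega,\kappa(H)b\Omega\ra|\geq c\eps$.

Write $\kappa(s)=\int\check\kappa(t)e^{ist}dt$ and put
$$S=\int_{-L}^L\check\kappa(t)\,\alpha_t(S_0)\,dt,\qquad
Z=Sb\in\cA_{L+1}.$$
In norm, $S$ differs by $O(r^\infty)$ from the corresponding integral
$S_\infty$ over $\RR$. The latter is self-adjoint and satisfies
$S_\infty\Omega=\kappa(H)S_0\Omega$. It changes the energy by at most
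$4$, so $\Pi_1S_\infty=\Pi_1S_\infty\Pi_5$. Using also \eqref{eq:bfree},
we arrive at
\begin{equation}\label{eq:Z}
\begin{gathered}
|\omega(Z)|\geq c\eps,\qquad\|\Pi_1Z\Omega\|\leq C\eps,\\
\|Z\|\leq CL,\qquad\omega_0(Z^*Z)=O(r^\infty).
\end{gathered}
\end{equation}

\emph{Step 4: summation over translates.} Let $x$ run through the points
of $5L\ZZ^3$ with $|x|\leq1/(2r)$. Their number $K$ is comparable to
$(rL)^{-3}$, and by \eqref{eq:eps}
$$K\eps^2\geq c\,n^{-2}r^{-3/20}\geq L^2 .$$
As $\eps\to0$, we also have $K\eps\to\infty$. Put
$Z_x=\alpha_{(0,x)}(Z)$ and $T=\sum_xZ_x\in\cA_{1/r}$.

For $x\neq y$ and $|t|\leq L$ the operators $Z_y^*$ and $\alpha_t(Z_x)$
commute. So the functions $\la Z_y\Omega,e^{itH}Z_x\Omega\ra$ and
$\la Z_x^*\Omega,e^{-itH}Z_y^*\Omega\ra$ agree on $[-L,L]$, and Lemma
\ref{lem:cluster} with $E=1$ gives
$$|\omega(Z_xZ_y^*)|=|\omega(Z_y^*Z_x)|\leq\|\Pi_1Z\Omega\|^2+O(r^\infty)
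\leq C\eps^2 .$$
Therefore
$$\|T^*\Omega\|^2\leq CKL^2+CK^2\eps^2\leq CK^2\eps^2 .$$
Consider the projection $Q=1(T^*T>1)$. By \eqref{eq:Z},
$$\omega_0(Q)\leq\omega_0(T^*T)\leq K^2\omega_0(Z^*Z)\to0 .$$
On the other hand,
$$cK\eps\leq|\omega(T)|\leq\|T(1-Q)\|+|\la T^*\Omega,Q\Omega\ra|
\leq1+CK\eps\,\omega(Q)^{1/2},$$
so that $\omega(Q)$ stays away from zero. All these projections belong
to the algebra $\cA_1$ of the original theory, and we have a
contradiction to \eqref{eq:ac}.
\end{proof}

\section{Haag's theorem for locally Fock fields}\label{sec:haag}

The matrix $M$ is the only candidate for the squared mass, and it
remains to see that the current $(\partial_t^2-\Delta+M)\phi$ vanishes.
At short distances we can transport this current to Fock space. There
it will have no one-particle component in the limit, and yet its
correlations will decay more slowly than those of two or more particles
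can.

\subsection{Correlations in the massless Fock space}
We examine the $n$-particle components of a local observable one at a
time. The same device is used in \cite[Section 3]{KS} to confine
additive flows to the one-particle space. For expansions of local
observables of the free field at low energy, see \cite{Bo}. We need
bounds in terms of $\|S\Omega_0\|$ rather than the operator norm $\|S\|$.

For $n\geq1$ let $\cR_n$ be the closed \emph{real} span, in the massless
Fock space, of the vectors $\hat h^{\otimes n}$ with $h$ supported in
$B_1$.

\begin{lemma}\label{lem:fock}
1) If $S\in\cA_1^0$ is self-adjoint, then the $n$-particle component of
$S\Omega_0$ lies in $\cR_n$.

2) For $\psi\in\cR_n$ and $E\leq1$ we have
$\|\Pi_E^0\psi\|\leq CE^n\|\psi\|$, with $C$ independent of $n$.

3) For $\psi\in\bigoplus_{n\geq2}\cR_n$ and $|x|\geq4$ we have
$$|\la\psi,U_0(0,x)\psi\ra|\leq C|x|^{-7/2}\|\psi\|^2 .$$

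4) If $\psi_j\in\cR_1$ converges weakly to zero and $|x|\geq4$, then
$\la\psi_j,U_0(0,x)\psi_j\ra\to0$.
\end{lemma}

\begin{proof}
1) For $S=\lambda W_0(h)+\bar\lambda W_0(-h)$ the component is
$$2\operatorname{Re}(\lambda i^n)\,e^{-\|\hat h\|^2/2}\,(n!)^{-1/2}\,
\hat h^{\otimes n}.$$
The general case follows by Kaplansky's density theorem.

2) We may assume that $\psi$ is a finite real combination of tensor
powers. Write $(k_1,\dots,k_n)=s(y_1,\dots,y_n)$ with $\sum|y_j|=1$, so
that $s$ is the energy. The measure $\prod d^3k_j/|k_j|$ is the product
of $s^{2n-1}ds$ and a measure in $y$.

Fix $y$ with all $y_j\neq0$. The function
$s\mapsto\hat f(sy_j)+is|y_j|\hat g(sy_j)$ on $\RR$ is the Fourier
transform of a real test function supported in $[-|y_j|,|y_j|]$. Hence
each coordinate of $\psi(sy)$ agrees for $s>0$ with the Fourier
transform $G(s)$ of a real test function supported in $[-1,1]$. For such
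functions $|G(-s)|=|G(s)|$, and
$$\sup|G|^2\leq C\int_\RR|G|^2\leq C\int_{|s|\geq1}|G|^2 .$$
The last inequality holds because the compression of the unitary Fourier
transform to $L^2[-1,1]$ has norm less than one: it is compact, and a
non-zero function and its Fourier transform cannot both have compact
support. We get
$$\int_0^E|G|^2s^{2n-1}ds\leq CE^{2n}\int_1^\infty|G|^2s^{2n-1}ds,$$
and it remains to integrate over $y$ and to sum over the coordinates.

3) Put $D=|x|-2$. By locality of the free field,
$\la\hat h,U_0(t,x)\hat h'\ra$ is real for $|t|\leq D$ and $h,h'$
supported in $B_1$. So $\la\psi,U_0(t,x)\psi\ra$ agrees with its complex
conjugate for $|t|\leq D$. By Lemma \ref{lem:cluster} and part 2),
$$|\la\psi,U_0(0,x)\psi\ra|\leq\bigl(CE^4+C_l(ED)^{-l}\bigr)\|\psi\|^2
\qquad(E\leq1).$$
Take $E=D^{-7/8}$ and $l=28$.

4) We have
$2\|\hat h\|^2=\||\nabla|^{-1/2}f\|_2^2+\||\nabla|^{1/2}g\|_2^2$. For $h$
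supported in $B_1$ this controls the norm of $h$ in the Sobolev space of
order $-\frac12$. By Rellich's theorem, $\hat h\mapsto h$ extends to a
compact real linear map from $\cR_1$ to the Sobolev space of order $-1$.
The form $\la\hat h,U_0(0,x)\hat h'\ra$ is continuous in the latter
norm, because the free two-point function is smooth at spacelike
separation.
\end{proof}

The next statement is the usual consequence of local normality, which
goes back to Roberts \cite{Ro}.

\begin{lemma}\label{lem:norm}
In a locally Fock theory, the norm of the restriction of
$\omega-\omega_0$ to $\cA_r$ tends to zero as $r\to0$.
\end{lemma}

\begin{proof}
Otherwise weak compactness gives a self-adjoint $S\in\bigcap_r\cA_r$
with $\omega(S)\neq\omega_0(S)$. View $S$ as an operator on Fock space.
By Lemma \ref{lem:fock} and dilation invariance,
$\|\Pi_E^0(S-\omega_0(S))\Omega_0\|\leq CEr\|S\|$ whenever $Er\leq1$.
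Letting $r\to0$ we see that $S\Omega_0\in\CC\Omega_0$. Since $\Omega_0$
is separating, $S$ is a scalar, which is a contradiction.
\end{proof}

\subsection{The field equation}
We can now show that the current annihilates the vacuum.

\begin{proposition}\label{prop:equation}
In a locally Fock canonical field theory we have
$(M-m^2)\,d\rho(m)=0$.
\end{proposition}

\begin{proof}
By positivity of $\rho$ it is enough to show that the diagonal entries
of $(M-m^2)\,d\rho\,(M-m^2)$ vanish. Let $\nu$ be, say, the first of
them, and assume $\nu\neq0$. Theorem \ref{thm:moments} gives
$\nu([0,\Lambda])=O(\Lambda^{5/4})$. So the upper semicontinuous
function $\Lambda^{-4/3}\nu([0,\Lambda])$ attains a positive maximum on
each half-line $[j,\infty)$, $j\in\NN$. This yields $\Lambda_j\to\infty$
such that
$$\nu([0,t\Lambda_j])\leq t^{4/3}\nu_j\quad(t\geq1),\qquad
\text{where }\ \nu_j:=\nu([0,\Lambda_j])\geq c .$$

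Fix $x\in\RR^3$ with $R:=|x|\geq4$. Constants will depend neither on
$R$ nor on $j$, and limits are taken for $j\to\infty$ at fixed $R$. Put
$r_j=1/(R\Lambda_j)$, and let $\mu_j$ be the image of $\nu/\nu_j$ under
$m\mapsto r_jm$. Then
\begin{equation}\label{eq:mu}
\mu_j([0,1/R])=1,\qquad\mu_j([0,t])\leq(Rt)^{4/3}\quad(t\geq1/R).
\end{equation}
We mark the objects of the theory at scale $r_j$ by a superscript $j$.
In this theory consider the vector
$$\xi_j=r_j^{-2}\nu_j^{-1/2}\,(r_j^2M-m^2)\,e_1\hat F .$$
It lies in $\cK^j$ by \eqref{eq:inK}, and its spectral measure for the
translations is $|\hat F|^2\,d\mu_j(m)\,d^3k/(2(2\pi)^3p_0)$. We need
three of its properties.

First, \eqref{eq:mu} and the rapid decrease of $\hat F$ give
\begin{equation}\label{eq:xinorm}
\|\xi_j\|^2+\|H^j\xi_j\|^2\leq CR^{4/3}.
\end{equation}

Secondly, if $\Delta_m$ denotes the free two-point function of mass $m$,
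then
$$\la\xi_j,U^j(0,x)\xi_j\ra=\int d\mu_j(m)\iint F(z)F(z')\,
\Delta_m\bigl(z-z'-(0,x)\bigr)\,dz\,dz' .$$
The argument of $\Delta_m$ is spacelike, of Minkowski length
$s\in[R-2,R+2]$. There $\Delta_m=mK_1(ms)/(4\pi^2s)$, with the modified
Bessel function $K_1$, and $\Delta_0=1/(4\pi^2s^2)$. This is positive
for all $m$ and at least $cR^{-2}$ for $m\leq1/R$. Hence
\begin{equation}\label{eq:lower}
\la\xi_j,U^j(0,x)\xi_j\ra\geq cR^{-2}.
\end{equation}

Thirdly, for $h\in\cD$ the function
$w(m)=\int\hat F\,\hat h\,d^3k/(2(2\pi)^3p_0)$ is bounded and continuous
on $[0,\infty)$, and
\begin{equation}\label{eq:orth}
\la\xi_j,\Phi^j(h)\Omega\ra
=\nu_j^{-1/2}\int e_1^*(M-m^2)\,d\rho(m)\,w(r_jm)\longrightarrow0 .
\end{equation}
Here we have used dominated convergence and $\int(M-m^2)\,d\rho=0$,
which follows from \eqref{eq:sumrule} and the definition of $M$.

Now we pass to Fock space. Let $\delta_j$ be the norm of
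$\omega-\omega_0$ on $\cA_{\sqrt{r_j}}=\cA^j_{1/\sqrt{r_j}}$. By Lemma
\ref{lem:norm}, $\delta_j\to0$. In view of \eqref{eq:xinorm} we can apply
Corollary \ref{cor:bounded} with errors $\eta_j$ which tend to zero
sufficiently slowly, and obtain self-adjoint $S_j\in\cA_1^j$ with
$$\|S_j\Omega-\xi_j\|\to0,\qquad(1+\|S_j\|^2)\,\delta_j\to0 .$$
Transport $S_j$ to $\cA_1^0$ by the isomorphism $W^j(h)\mapsto W_0(h)$,
and let $\psi_j$ be the result of applying this operator to $\Omega_0$.
Comparing $\omega$ with $\omega_0$ on $S_j$, on $S_j^2$ and on
$S_j\alpha^j_{(0,x)}(S_j)$, we get
\begin{equation}\label{eq:transfer}
\begin{gathered}
\la\Omega_0,\psi_j\ra=o(1),\qquad\|\psi_j\|^2=\|\xi_j\|^2+o(1),\\
\la\psi_j,U_0(0,x)\psi_j\ra=\la\xi_j,U^j(0,x)\xi_j\ra+o(1).
\end{gathered}
\end{equation}

The one-particle component of $\psi_j$ converges weakly to zero. To see
this, fix $h\in\cD$ and $\lambda>0$, and put $\chi(s)=s\,1(|s|\leq\lambda)$.
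The same comparison gives
$$\la\psi_j,\chi(\Phi_0(h))\Omega_0\ra
-\la S_j\Omega,\chi(\Phi^j(h))\Omega\ra\to0 .$$
By \eqref{eq:sumrule} and dominated convergence,
$\|\Phi^j(h)\Omega\|\to\|\Phi_0(h)\Omega_0\|$. Therefore the truncation
error
$$\|(\Phi^j(h)-\chi(\Phi^j(h)))\Omega\|^2
=\|\Phi^j(h)\Omega\|^2-\omega\bigl(\chi(\Phi^j(h))^2\bigr)$$
converges to the corresponding error in the free theory, which is small
for large $\lambda$. Thus \eqref{eq:orth} implies
$\la\psi_j,\Phi_0(h)\Omega_0\ra\to0$. The vectors $\Phi_0(h)\Omega_0$ are
dense in the one-particle space and $\psi_j$ is bounded, so the weak
convergence follows.

Finally we decompose $\la\psi_j,U_0(0,x)\psi_j\ra$ according to the
particle number. The vacuum contributes $o(1)$ by \eqref{eq:transfer},
and so does the one-particle space by part 4) of Lemma \ref{lem:fock}.
The rest is estimated by part 3). With \eqref{eq:xinorm},
\eqref{eq:lower} and \eqref{eq:transfer} we obtain
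$$cR^{-2}\leq CR^{-7/2}R^{4/3}=CR^{-13/6}.$$
For large $R$ this is false.
\end{proof}

This determines the two-point function. As in the Jost--Schroer theorem
\cite{SW}, it then determines the whole theory.

\begin{theorem}\label{thm:main}
Every locally Fock canonical field theory in $3+1$ dimensions is free.
More precisely, after subtracting the constant $v$ and making an
orthogonal change of the $N$ components, $(\HH,U,W,\Omega)$ is unitarily
equivalent to the free theory with some masses $m_1,\dots,m_N\geq0$.
\end{theorem}

\begin{proof}
We may assume $M=\operatorname{diag}(m_1^2,\dots,m_N^2)$. By Proposition
\ref{prop:equation} the $j$-th row of $\rho$ is concentrated at $m_j$,
and \eqref{eq:sumrule} gives
$\rho=\operatorname{diag}(\delta_{m_1},\dots,\delta_{m_N})$. For this
measure the set of all $\hat h$ is dense in $L^2(\rho)$.

Fix $h$ and put $e(s)=\omega(W(sh))$, so that
$$e'(s)=i\la\Omega,W(sh)\hat h\ra=i\la\hat h,W(sh)\Omega\ra .$$
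For $h'\in\cD$ the Weyl relations give
$$\la\hat h',W(sh)\Omega\ra-\la\Omega,W(sh)\hat h'\ra
=-2s\operatorname{Im}\la\hat h',\hat h\ra\,e(s).$$
Letting $\hat h'\to i\hat h$ we find $e'(s)=-s\|\hat h\|^2e(s)$. Hence
$\omega(W(h))=e^{-\|\hat h\|^2/2}$. Since $\Omega$ is cyclic, we can
identify $(\HH,W,\Omega)$ with the Fock representation for the masses
$m_j$. By (b), the spatial translations are the free ones.

It remains to identify the time evolution. Let $h_t\in\cD$ be given by
the free evolution, $\hat h_t=e^{itp_0}\hat h$. The self-adjoint
operators $\alpha_t(\Phi(h))$ and $\Phi(h_t)$ are affiliated with some
$\cA_R$, and by (d) they agree on $\Omega$. So they agree on all vectors
$W(h')\Omega$ with $h'$ supported outside $B_R$. These vectors span a
core for $\Phi(h_t)$. Indeed, let $\Psi$ be orthogonal to their images
under $\Phi(h_t)+i$, and write $\exp(\psi)$ for the exponential vector of
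$\psi\in L^2(\rho)$. The entire function
$\psi\mapsto\la\Psi,(\Phi(h_t)+i)\exp(\psi)\ra$ vanishes on the real
space of the $i\hat h'$, and thus on its complex span. This span is dense
by the Reeh--Schlieder theorem. As the exponential vectors span a core,
$\Psi=0$. We conclude that $\alpha_t(W(h))=W(h_t)$, so $U(t,0)$ is the
free evolution.
\end{proof}

Haag's theorem is usually formulated for irreducible time-zero fields.
In that setting, local commutativity can take the place of (c).

\begin{corollary}\label{cor:irreducible}
Let $(\HH,U,W,\Omega)$ satisfy all requirements of Definition
\ref{def:theory} except possibly (c). Assume that $W$ is irreducible and
locally Fock on every ball, and that $\alpha_t(W(h))$ commutes with
$W(h')$ whenever the supports of $h$ and $h'$ have distance greater than
$|t|$. Then the conclusion of Theorem \ref{thm:main} holds.
\end{corollary}

\begin{proof}
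We use two facts about the massive free field and radii $R_1<R_2$. There
is a type I factor between the algebras of $B_{R_1}$ and $B_{R_2}$
\cite{Bu1}. Moreover, by Araki's duality theorem \cite{Ar}, the relative
commutant of these two algebras is generated by the Weyl operators
supported in the shell $R_1<|x|<R_2$. Both facts extend to $N$ components
by taking tensor products, and to the algebras $\cA_R$ by the local Fock
property.

Let $h$ be supported in $B_R$. There is $R_1<R_2:=R+|t|$ such that
$X=\alpha_t(W(h))$ commutes with all Weyl operators supported in
$|x|>R_1$. Choose a type I factor $\cN$ with
$\cA_{R_1}\subset\cN\subset\cA_{R_2}$. For $R_3>R_2$ the algebra
$\cN'\cap\cA_{R_3}$ lies in $\cA_{R_1}'\cap\cA_{R_3}$ and so commutes
with $X$. Since $\cA_{R_3}=\cN\,\bar\otimes\,(\cN'\cap\cA_{R_3})$ and $W$
is irreducible, these algebras generate $\cN'$. Hence
$X\in\cN\subset\cA_{R+|t|}$. This proves (c), and Theorem \ref{thm:main}
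applies.
\end{proof}

\subsection{An example of a reducible locally Fock field}
Some condition like (c) or irreducibility is necessary. Take the free
theory with two components $\phi_1,\phi_2$ of different masses $m_1,m_2$,
and keep only the time-zero fields of $\phi=(\phi_1+\phi_2)/\sqrt2$. They
form a Weyl system with one component and with
$$\rho=\tfrac12(\delta_{m_1}+\delta_{m_2}).$$
The complex span of the vectors $\hat f+ip_0\hat g$ is dense in
$L^2(\rho)$, because $p_0$ takes different values on the two mass shells.
So $\Omega$ is cyclic, and (a), (b) and (d) hold. By \cite{EF} the
two-component theory is locally equivalent to the massless one, in which
$(\phi_1+\phi_2)/\sqrt2$ is a massless free field. Thus $\phi$ is locally
Fock on every ball, but it satisfies no Klein--Gordon equation.

The dimension is essential as well. We have used it in the Sobolev
inequality, in counting the translates in Theorem \ref{thm:moments}, and
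in the exponents of Lemma \ref{lem:fock}. In $1+1$ dimensions the
analogue of Theorem \ref{thm:main} is false by \cite{GJ3}. Our arguments
do not decide the case of $2+1$ dimensions.

\end{document}
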